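\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathsf{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}{Definition}

\begin{document}

\title{Finiteness of Delsarte-tight spherical codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in each dimension $d\geq 3$ only finitely many spherical codes attain the linear programming bound. More precisely, every code with a small minimal angle $\theta$ misses the bound by a proportion of at least $\theta^{2/3+o(1)}$, and the exponent $2/3$ cannot be improved in general. The proof rests on a Euclidean stability theorem: sphere packings which are tight for the Cohn--Elkies bound are periodic.
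\end{abstract}

\section{Definitions and main results}

A $(d,N,s)$-code is a set of $N$ points of $\mathbb{S}^{d-1}$ in which distinct points have inner product at most $s$. Let $A(d,\theta)$ be the largest $N$ for which a $(d,N,\cos\theta)$-code exists.

Let $Q_0,Q_1,\ldots$ be the Gegenbauer polynomials of $\mathbb{S}^{d-1}$, with $Q_i(1)=1$. By Schoenberg \cite{Sch}, the continuous positive definite kernels $f(\langle x,y\rangle)$ on the sphere are exactly those with $f=\sum f_iQ_i$, $f_i\geq0$, $\sum f_i<\infty$. We call such an $f$ \emph{admissible} for $\theta$ if $f_0>0$ and $f\leq0$ on $[-1,\cos\theta]$. The linear programming bound of Delsarte, Goethals and Seidel \cite{DGS} states that
$$A(d,\theta)\leq L(d,\theta):=\inf\{f(1)/f_0:\ f\text{ is admissible for }\theta\}.$$

\begin{definition}[\cite{BG}]
A $(d,N,\cos\theta)$-code is Delsarte-tight if $N=f(1)/f_0$ for some polynomial $f$ admissible for $\theta$.
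\end{definition}

B\"or\"oczky and Glazyrin \cite{BG} proved that Delsarte-tight codes are stable. Few such codes are known: the regular polygons, simplices and cross polytopes, the icosahedron, the $600$-cell, several codes coming from $E_8$ and the Leech lattice, and a family coming from generalized quadrangles (see \cite[Table 1]{CK}). Cohn and Kumar \cite{CK} conjectured that their proof of universal optimality applies to every Delsarte-tight code, and that each dimension $d\geq3$ has finitely many universal optima. Together these conjectures predict the following statement, which we prove directly.

\begin{theorem}[Finiteness of Delsarte-tight codes]\label{thm:finite}
For each $d\geq3$ there are only finitely many Delsarte-tight codes in $\mathbb{S}^{d-1}$, up to isometry.
\end{theorem}

Finiteness was known for sharp codes, that is, $m$-distance $(2m-1)$-designs, which attain the bound with the polynomials of Levenshtein \cite{Lev}. They carry $Q$-polynomial association schemes \cite{DGS}, so the theorem of Martin and Williford \cite{MW} applies; for tight designs see Bannai and Damerell \cite{BD}. A general Delsarte-tight code need not be sharp, as the $600$-cell shows, and nothing is assumed about the degree or the roots of $f$.

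Theorem \ref{thm:finite} follows from a quantitative result.

\begin{theorem}[The gap in the linear programming bound]\label{thm:gap}
For each $d\geq3$ there are $C,\theta_0>0$ such that, for $0<\theta<\theta_0$,
$$A(d,\theta)\leq\left(1-\frac{\theta^{2/3}}{\log^C(1/\theta)}\right)L(d,\theta).$$
\end{theorem}

In particular, $L(d,\theta)-A(d,\theta)\geq\theta^{5/3-d+o(1)}\to\infty$. So even after rounding down, the bound is exact only for codes of bounded size. The power of $\theta$ is the best one valid in all dimensions.

\begin{theorem}[Optimality of the exponent]\label{thm:sharp}
If $d=9$ or $d=25$, then $A(d,\theta)\geq(1-C\theta^{2/3})L(d,\theta)$ for some $C$ and all small $\theta$.
\end{theorem}

As $\theta\to0$ the sphere flattens to $\R^n$, where $n=d-1$. By a \emph{packing} we mean a subset of $\R^n$ with mutual distances at least $1$. Its density is the number of points per unit volume, and $\rho_n$ is the largest possible density. An \emph{auxiliary function} is a continuous, integrable, radial, positive definite $F:\R^n\to\R$ with $F(0)=1$ and $F(x)\leq0$ for $|x|\geq1$. The bound of Cohn and Elkies \cite{CE} is $\rho_n\leq1/\widehat F(0)$. Its equality case is described by the following notion.

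\begin{definition}
A packing $Y$ is tight for $F$ if $\sum_{y\in Y}F(z-y)=1$ for almost all $z\in\R^n$.
\end{definition}

\begin{theorem}[Periodicity of tight packings]\label{thm:periodic}
Let $n\geq2$.
\begin{enumerate}[(a)]
\item If $F$ is an auxiliary function of class $C^2$, then all packings tight for $F$ are periodic, and they form finitely many congruence classes.
\item If the Cohn--Elkies bound is sharp in $\R^n$, meaning that $\inf_F1/\widehat F(0)=\rho_n$, then some periodic packing has density $\rho_n$.
\end{enumerate}
\end{theorem}

The Cohn--Elkies bound is sharp for $n=8$ and $n=24$ \cite{Via,CKMRV}. In these two cases B\"or\"oczky, Radchenko and Ramos \cite{BRR} derived local stability from the explicit roots of the optimal functions. In several other dimensions computations show that the bound is not sharp (see Li \cite{Li}). Our argument needs no information on sharpness or on the roots of $F$. The price is that it uses compactness, so the constants in Theorem \ref{thm:gap} are not effective.

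Several ideas are borrowed. The step from a spectral gap to determination by a half-line, and then to periodicity, was used in dimension one by Iosevich and Kolountzakis \cite{IK}; see also \cite{BSW} and, in higher dimensions, \cite{LR}. The passage from half-spaces to balls follows Boyle and Lind \cite{BL}. Those periodicity arguments work with a finite or discrete alphabet, which we replace by an exponential stability estimate. The estimate combines the compactness method of Avellaneda and Lin \cite{AL} with classical deformation arguments for packings (see \cite{Con}).

Section \ref{sect:euclid} contains the proof of Theorem \ref{thm:periodic}(a). In Section \ref{sect:local} we show that a code which nearly attains the bound looks locally like a tight packing, with a linear error estimate. Section \ref{sect:phases} collects facts about functions with values in a torus. They are used in Section \ref{sect:curv} to show that curvature makes the error large, which gives Theorems \ref{thm:finite} and \ref{thm:gap}. Theorems \ref{thm:sharp} and \ref{thm:periodic}(b) are proved in Section \ref{sect:sharp}.

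\section{Stability of tight packings}\label{sect:euclid}

Throughout, $n\geq2$, and $c,C$ are positive constants which may change from line to line. We write $B_r(z)$ for an open ball, $B_r=B_r(0)$, and $F(r)$ for the value of $F$ at distance $r$ from $0$. Two packings are \emph{$\varepsilon$-close on $B$} if every point of either one lying in $B$ is within $\varepsilon$ of the other. This defines local convergence, for which the space of packings is compact.

Let $F$ be any auxiliary function. For sets $Z$ with mutual distances at least $1/2$,
\begin{equation}\label{boundary}
\sum_{y\in Z}\big|F*1_{B_R}(y)-\widehat F(0)1_{B_R}(y)\big|\leq C\int|F(x)|\min\{R^n,(1+|x|)R^{n-1}\}\,dx=o(R^n).
\end{equation}
If also $Z\subset B_R$, apply positive definiteness to the measure $\sum_{y\in Z}\delta_y-\frac{|Z|}{|B_R|}1_{B_R}$. This gives
\begin{equation}\label{energy}
\sum_{x,y\in Z}F(x-y)\geq\widehat F(0)\frac{|Z|^2}{|B_R|}-o(R^n).
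\end{equation}

In the rest of the section $F$ is of class $C^2$, and the set $\Omega$ of its tight packings is assumed non-empty. It is invariant under isometries. Constants may depend on $F$.

\begin{lemma}\label{lem:basic}
The set $\Omega$ is compact, and the following hold for $Y\in\Omega$.
\begin{enumerate}[(a)]
\item $\sum_{y\in Y}F(z-y)\geq1$ for all $z$. Hence every unit ball meets $Y$, and $F(x-y)=0$ for distinct $x,y\in Y$.
\item $Y$ has density $1/\widehat F(0)=\rho_n$.
\item $F(1)=0$ and $F'(1)<0$.
\item The radial open set $U=\{\widehat F>0\}$ is unbounded.
\end{enumerate}
\end{lemma}

\begin{proof}
For a test function $\chi$, the series $\sum_{y\in Y}F*\chi(y)$ converges uniformly over all packings $Y$, so $\Omega$ is closed. The sum in (a) is upper semicontinuous, since locally all but finitely many of its terms are non-positive. This proves (a). For (b), integrate the sum over $B_R$ and use (\ref{boundary}); by (\ref{energy}), no packing is denser.

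For (c), apply (\ref{energy}) to $(1-t)Y\cap B_R$ with small $t>0$. The off-diagonal terms add up to at least $nt-o(1)$ per point. The positive ones come from distances in $[1-t,1]$, and there are at most $C$ of them per point. Thus $\max_{[1-t,1]}F\geq ct$. Since $F(1)\leq0$, (c) follows.

If $U$ is bounded, then $F(r)$ is an entire function of exponential type, so it has $O(R)$ zeros in $[0,R]$. We show that $Y$ determines more distances than this (compare \cite{IL}). Fix distinct $x,x'\in Y$ and let $r$ be large. The values of $|z-x|-|z-x'|$ on the sphere $|z|=r$ cover an interval of length $1$, and near this sphere the gradient is $O(1/r)$. By (a), the function takes at least $cr$ values at the points of $Y$ within distance $1$ of the sphere. So $Y$ determines at least $c\sqrt r$ distances in $[r-C,r+C]$. All of them are zeros of $F$, a contradiction.
\end{proof}

Fix $a\in(0,1)$ such that $F(r)\leq-c(r-1)$ on $[1,1+a]$. No distance in a tight packing lies in $(1,1+a]$. We write $x\sim y$ and call $\{x,y\}$ a \emph{contact} if $|x-y|=1$. For a function $v$ on $Y$, let $D(v)$ be the sum of $|v_x-v_y|^2$ over all contacts. We call $v$ \emph{harmonic} if $\sum_{y\sim x}(v_y-v_x)=0$ for all $x$.

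\begin{lemma}\label{lem:extend}
Affine functions are harmonic on every $Y\in\Omega$. For every finitely supported $v:Y\to\R$ there is a smooth function $\tilde v$ on $\R^n$ with
$$\int|\nabla\tilde v|^2+\sum_{x\in Y}\int_{B_1(x)}|\tilde v-v_x|^2\leq C\,D(v).$$
\end{lemma}

\begin{proof}
Let $x\in Y$, and let $Z\subset Y$ be a finite set containing $Y\cap B_2(x)$. By Lemma \ref{lem:basic}(a), $\sum_{y\in Z}F(z-y)$ has a local minimum at $z=x$. The terms with $|x-y|>1$ or $y=x$ have local maxima there. Taking the gradient and using $F'(1)\neq0$, we get $\sum_{y\sim x}(y-x)=0$. Taking the Laplacian, we get $\sum_{y\in Z}\Delta F(x-y)\geq0$.

Put $\mu=\sum v_x\delta_x$, and let $Z$ contain all points of $Y$ within distance $2$ of the support of $v$. Since $\Delta F(x-y)\leq0$ when $|x-y|>1$,
\begin{align*}
4\pi^2\int|\xi|^2\widehat F|\widehat\mu|^2&=-\sum_{x,y\in Z}v_xv_y\Delta F(x-y)\\
&=\frac12\sum_{x,y\in Z}(v_x-v_y)^2\Delta F(x-y)-\sum_{x\in Z}v_x^2\sum_{y\in Z}\Delta F(x-y)\leq C\,D(v).
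\end{align*}
Let $\Gamma(x)=e^{-\pi|x|^2}$ and $\tilde v=F*\Gamma*\mu$. The measures $\delta_x$, $x\in Y$, are orthonormal for the form with kernel $F(x-y)$. By Bessel's inequality for $\mu-\Gamma*\mu$,
$$\sum_{x\in Y}|v_x-\tilde v(x)|^2\leq\int\widehat F\,|1-\widehat\Gamma|^2|\widehat\mu|^2\leq C\,D(v).$$
As $\widehat F$ is bounded, we also have $\|\nabla\tilde v\|_{H^n}^2\leq C\,D(v)$. Sobolev's inequality gives $\sum_x\sup_{B_1(x)}|\nabla\tilde v|^2\leq C\,D(v)$, and the lemma follows.
\end{proof}

A \emph{flex} of $Y$ is a map $u:Y\to\R^n$ with $\langle u_x-u_y,x-y\rangle=0$ whenever $x\sim y$. It is \emph{trivial} if $u_x=Wx+b$ with $W$ skew-symmetric.

\begin{lemma}\label{lem:flex}
Let $u$ be a flex of $Y\in\Omega$ of at most polynomial growth. If $u$ is harmonic, or if $Y$ is periodic, then $u$ is trivial.
\end{lemma}

\begin{proof}
We will use twice that, for a symmetric matrix $M\neq0$, there are arbitrarily small real $t$ with $\det(I+tM)<1$.

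\emph{The harmonic case.} If $h$ is harmonic and $\chi$ has finite support, summation by parts gives
\begin{equation}\label{cacc}
D(\chi h)=\sum_{\text{contacts}}\langle h_x,h_y\rangle(\chi_x-\chi_y)^2 .
\end{equation}
Suppose $u$ is not trivial. Let $e(R)$ be its distance from the trivial flexes in $\ell^2(Y\cap B_R)$. This function is eventually positive and grows at most polynomially, so $e(4R)\leq Ce(R)$ along a sequence $R\to\infty$. For these $R$ put $u^R=R^{n/2}(u-t^R)/e(4R)$, where $t^R$ is the nearest trivial flex on $B_{4R}$.

Take a $C/R$-Lipschitz function $\chi$ equal to $1$ on $B_{2R}$ and to $0$ outside $B_{3R}$. By (\ref{cacc}), $D(\chi u^R)\leq CR^{n-2}$. Apply Lemma \ref{lem:extend} to $v=\chi u^R$. The maps $z\mapsto\tilde v(Rz)$ are bounded in $H^1(B_2)$, so a subsequence converges in $L^2(B_2)$ to some $w\in H^1(B_2)$. The same lemma shows that, for every ball $B$ with closure in $B_2$ and every affine map $\ell$,
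\begin{equation}\label{blowdown}
\limsup_R R^{-n}\sum_{x\in Y\cap RB}|u^R_x-\ell(x/R)|^2\leq C\int_B|w-\ell|^2 .
\end{equation}

At almost every $z$, the map $w$ is differentiable in the $L^2$ sense \cite[Theorem 3.4.2]{Zie}. That is, $\int_{B_s(z)}|w-\ell|^2=o(s^{n+2})$ as $s\to0$, for an affine $\ell$ with linear part $\nabla w(z)$. Let $M$ be the symmetric part of $\nabla w(z)$. The map $h_x=R(u^R_x-\ell(x/R))$ is harmonic, and $\langle h_x-h_y,x-y\rangle=-\langle M(x-y),x-y\rangle$ for $x\sim y$. By (\ref{cacc}) and (\ref{blowdown}), the sum of $\langle M(x-y),x-y\rangle^2$ over the contacts in $RB_{s/2}(z)$ is an arbitrarily small multiple of $(sR)^n$, if first $s$ is small and then $R$ is large. Hence there are arbitrarily large balls in which this sum is arbitrarily small. A limit of translates of $Y$ is then a packing $Y'\in\Omega$ with $\langle M(x-y),x-y\rangle=0$ for all contacts.

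For small $t$ the set $(I+tM)^{1/2}Y'$ is a packing, because contacts keep their length and the other distances in $Y'$ exceed $1+a$. It cannot be denser than $Y'$, so $M=0$. Thus $\nabla w$ is skew-symmetric almost everywhere, and therefore $w(z)=Wz+b$ with $W$ skew-symmetric. Now (\ref{blowdown}) with $B=B_1$ and $\ell=w$ gives $e(R)/e(4R)\to0$, a contradiction.

As a consequence, the contact graph is connected: the indicator of a component, times a fixed vector, is a bounded harmonic flex.

\emph{The periodic case.} Let $\Lambda$ be a lattice of periods. First suppose that $u_x=Mx+O(1)$ with $M$ symmetric. For small $t$ the points $x+tu_x$ form a packing, in which a contact acquires length $(1+t^2|u_x-u_y|^2)^{1/2}$. Its density is $\rho_n/\det(I+tM)$, so $M=0$. Then (\ref{energy}) and the choice of $a$ show that the mean of $|u_x-u_y|^2$ over all contacts is zero.

Apply this to the real and imaginary parts of a complex flex with $u_{x+\lambda}=\zeta(\lambda)u_x$, where $\zeta$ is a unitary character of $\Lambda$. Here $|u_x-u_y|$ is periodic, so it vanishes on contacts and $u$ is constant. In particular $u=0$ if $\zeta\neq1$. Thus the flex equations form a convolution system on $\Lambda$ whose matrix symbol is injective at every $\zeta\neq1$. The Fourier transform of a flex of polynomial growth is therefore supported at $\zeta=1$, so the flex is a polynomial on each $\Lambda$-coset in $Y$.

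By induction on the degree, $u_{x+\lambda}-u_x=W_\lambda x+b_\lambda$ is trivial for each $\lambda\in\Lambda$. Differences commute, so $\langle W_\lambda\lambda',\lambda''\rangle$ is symmetric in $\lambda,\lambda'$. It is also skew in $\lambda',\lambda''$, hence zero. So $u$ is the sum of a linear map and a periodic one. After subtracting a trivial flex we are in the situation treated above, and $u$ is constant.
\end{proof}

Fix $r_0$ so large that, for each $Y\in\Omega$, every ball of radius $r_0-1$ contains a simplex of volume at least $1$ with vertices in $Y$. Suppose that a packing $Y'$ is $\varepsilon$-close to $Y\in\Omega$ on a ball $B$, with $\varepsilon<1/4$. Let $\tau x$ be the point of $Y'$ nearest to $x\in Y\cap B$. For $B_{r_0}(z)\subset B$ put
$$\omega(z)=\min_g\ \max_{x\in Y\cap B_{r_0}(z)}|\tau x-gx|,$$
where $g$ runs over the isometries of $\R^n$, and let $g_z$ be a minimizer. Comparing two minimizers on a common simplex gives
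\begin{equation}\label{chain}
|g_zx-g_{z'}x|\leq C(\omega(z)+\omega(z'))(1+|x-z|)\qquad\text{for }|z-z'|\leq1,\ x\in\R^n.
\end{equation}

\begin{lemma}\label{lem:contract}
There are $R_1\geq r_0$, $\varepsilon_1\in(0,a/4)$ and $C$ with the following property. Let a packing $Y'$ be $\varepsilon_1$-close to $Y\in\Omega$ on $B_{2R_1}$, and let $\beta$ be the maximum of $|\tau x-\tau y|-1$ over the contacts of $Y$ in this ball. If $Y'\in\Omega$, or if all members of $\Omega$ are periodic, then
$$\omega(0)\leq\frac12\sup_{|z|\leq R_1}\omega(z)+C\beta .$$
\end{lemma}

\begin{proof}
Otherwise take counterexamples $Y_k,Y_k'$ with $R_1=C=k$ and $\varepsilon_1=1/k$. The values $\omega_k$ of $\omega(0)$ are positive and tend to $0$. Moreover $\beta\leq\omega_k/k$, and $\omega\leq2\omega_k$ on $B_k$. By (\ref{chain}), the maps $u^k_x=(g_0^{-1}\tau x-x)/\omega_k$ satisfy $|u^k_x|\leq C(1+|x|)^2$ on $Y_k\cap B_k$.

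Along a subsequence, $Y_k\to Y\in\Omega$ and $u^k$ converges to a map $u$ on $Y$. The contact graphs converge too, since no distance lies in $(1,1+a]$. As $\beta=o(\omega_k)$, the limit $u$ is a flex. If $Y_k'\in\Omega$, then $\tau$ matches the contacts of $Y_k$ with those of $Y_k'$, so $u$ is harmonic by Lemma \ref{lem:extend}. In both cases Lemma \ref{lem:flex} gives $u_x=Wx+b$ with $W$ skew-symmetric. The isometry $x\mapsto g_0(e^{\omega_kW}x+\omega_kb)$ is then within $o(\omega_k)$ of $\tau$ on $Y_k\cap B_{r_0}$. This contradicts the definition of $\omega_k$.
\end{proof}

\begin{lemma}\label{lem:half}
Let $Y,Y'\in\Omega$. Suppose that every point $x=(x_1,\ldots,x_n)$ of either packing is within $Ce^{-cx_1}$ of the other. Then $Y=Y'$.
\end{lemma}

\begin{proof}
The measure $\mu=\sum_Y\delta_y-\sum_{Y'}\delta_y$ satisfies $F*\mu=0$. By Wiener's theorem \cite[Theorem 9.3]{Rud}, applied to mollifications of $\mu$, the distribution $\widehat\mu$ vanishes on $U$. Fix $\xi'\in\R^{n-1}$. As $U$ is radial and unbounded, it contains a product $J\times O$ of an open interval and a neighborhood of $\xi'$.

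Take $\chi\in C_c^\infty(\R)$ and $\psi$ with $\widehat\psi\in C_c^\infty(O)$, and put
$$g(t)=\int\chi(x_1-t)\psi(x_2,\ldots,x_n)\,d\mu(x).$$
This function is bounded and continuous, it decays exponentially as $t\to+\infty$, and $\widehat g$ vanishes on an interval. Let $q\neq0$ be a Schwartz function whose spectrum is a very short interval. Then $\widehat{qg}$ is continuous on a closed strip bounded on one side by $\R$, holomorphic inside, and zero on a real interval. Hence $qg=0$, and $g=0$ because the zeros of $q$ are isolated. So $\widehat\mu$ vanishes on $\R\times O$. Since $\xi'$ was arbitrary, $\mu=0$.
\end{proof}

\begin{proposition}\label{prop:rigid}
There is $R_2$ such that, if $Y,Y'\in\Omega$ are $\varepsilon$-close on $B_{R_2}$ with $\varepsilon\leq\varepsilon_1$, then $Y'=gY$ for an isometry $g$ with $|gx-x|\leq C\varepsilon(1+|x|)$.
\end{proposition}

\begin{proof}
Suppose $Y,Y'\in\Omega$ are $\varepsilon_1$-close on a large ball $B_r$. Then $\beta=0$, and iterating Lemma \ref{lem:contract} gives $\omega(z)\leq Ce^{-c(r-|z|)}$. Summing (\ref{chain}) along a radius, we obtain $|\tau x-g_0x|\leq Ce^{-c(r-|x|)}$ on $Y\cap B_{r-r_0}$. In particular, $g_0$ moves the points of $B_r$ by a bounded amount. So all points of $Y''=g_0^{-1}Y'$ in $B_{r-C}$ have the form $g_0^{-1}\tau x$ with $x\in Y\cap B_{r-r_0}$. Consequently,
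\begin{equation}\label{decay}
\text{every point $x$ of $Y$ or $Y''$ is within $Ce^{-c(r-|x|)}$ of the other packing.}
\end{equation}
For $|x|\geq r-C$ this is trivial by Lemma \ref{lem:basic}(a). The constants do not depend on $r$.

There is $R_2$ such that, for $r\geq R_2$, property (\ref{decay}) forces $Y$ and $Y''$ to be $\varepsilon_1$-close on $B_{r+1}$. Indeed, take counterexamples with $r\to\infty$. In each of them the offending point is at bounded distance from the boundary of $B_r$. Move this point to the origin, with the center of the ball on the positive $x_1$-axis. A limit of the resulting pairs contradicts Lemma \ref{lem:half}.

Now repeat the argument for $Y,Y''$ and $r+1$. For this pair the identity is a minimizer at $0$, so $Y''$ does not change again. By induction (\ref{decay}) holds for arbitrarily large $r$, and $Y=Y''$. Finally, $g_0$ moves the points of $Y\cap B_{r_0}$ by at most $2\varepsilon$, which gives the estimate.
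\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:periodic}(a)]
By Proposition \ref{prop:rigid}, congruence classes are open in the compact space $\Omega$, so there are finitely many. Given $Y\in\Omega$, compactness also provides $z_1,\ldots,z_m$ such that every translate $Y-z$ is $\varepsilon_1$-close on $B_{R_2}$ to some $Y-z_i$. By the proposition, some symmetry of $Y$ then moves $z$ into a fixed bounded set. The symmetry group of $Y$ is therefore cocompact, and it is discrete. By Bieberbach's theorem its translations form a lattice of full rank and finite index.
\end{proof}

\section{Local stability of almost Delsarte-tight codes}\label{sect:local}

From now on we rescale $\mathbb{S}^{d-1}$ to the sphere $S$ of radius $1/\theta$, with geodesic distance and volume $V$. Codes then have mutual distances at least $1$. The exponential map does not increase distances, so for a code $X$ and $z\in S$ the set $X_z=\exp_z^{-1}(X\setminus\{-z\})$ is a packing in $T_zS\cong\R^n$. Define the isometry
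$$T_{zz'}:T_{z'}S\to T_zS,\qquad T_{zz'}q=\exp_z^{-1}z'+\Pi q,$$
where $\Pi$ is parallel transport along the shortest geodesic. In a normal chart of radius $R$ the Christoffel symbols are $O(R\theta^2)$, provided $R\theta$ is small. Hence
\begin{equation}\label{charts}
|\exp_z^{-1}\exp_{z'}q-T_{zz'}q|\leq CR^3\theta^2\qquad\text{if }\dist(z,z')\leq R,\ |q|\leq R.
\end{equation}
Given $\Omega$, let $\alpha_r(z)$ be the infimum of those $\varepsilon\leq1$ for which $X_z$ is $\varepsilon$-close on $B_r$ to a member of $\Omega$. If there is no such $\varepsilon$, put $\alpha_r(z)=1$.

\begin{proposition}\label{prop:local}
Consider a sequence of angles $\theta\to0$, codes $X$ with $N$ points, and admissible functions $f$, such that $\gamma:=1-Nf_0/f(1)\to0$. After passing to a subsequence, there is a $C^2$ auxiliary function $F$ with $\widehat F(0)=\lim V/N$ and $\Omega\neq\emptyset$ such that, for each fixed $r$ and all small $\theta$,
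$$\avg_{z\in S}\alpha_r(z)\leq C_r(\gamma+\theta^2).$$
\end{proposition}

\begin{proof}
Normalize $f(1)=1$. Put $\varphi(t)=f(\cos\theta t)$ and $q_i(t)=Q_i(\cos\theta t)$, and write $\varphi(x,y)$ for $\varphi(\dist(x,y))$. The sums $M_i=\sum_{x,y\in X}q_i(x,y)$ are non-negative. Computing $\sum_{x,y\in X}\varphi(x,y)$ in two ways gives
\begin{equation}\label{slack}
\sum_{x\neq y}|\varphi(x,y)|+\sum_{i\geq1}f_iM_i=N\gamma .
\end{equation}
Since $(1-\gamma)A(d,\theta)\leq N\leq A(d,\theta)$ and $cV\leq A(d,\theta)\leq CV$, we may assume $N/V\to\rho\in(0,\infty)$.

\emph{Step 1: regularity.} Let $0<\sigma\leq1$. The mean of $\varphi(\cdot,y)$ over the sphere of radius $\sigma$ about $x$ is $\varphi_\sigma(x,y)$, where $\varphi_\sigma=\sum f_iq_i(\sigma)q_i$. By (\ref{slack}),
$$\sum_{x,y\in X}(\varphi-\varphi_\sigma)(x,y)=\sum_if_i(1-q_i(\sigma))M_i\leq2N\gamma .$$
The diagonal contributes $N(1-\varphi(\sigma))$. At distances greater than $2$ we have $\varphi_\sigma\leq0$, so those pairs contribute at least $-N\gamma$. There are at most $CN$ other pairs. Therefore
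$$\sum_if_i(1-q_i(\sigma))=1-\varphi(\sigma)\leq3\gamma+C\sum_if_i(1-q_i(\sigma))\max_{[1,2]}|q_i| .$$
We have $\max_{[1,2]}|q_i|\leq C(i\theta)^{-(n-1)/2}$ by \cite[Theorem 7.32.2]{Sze}. As $n\geq2$, the terms with $i\theta$ above a large constant can be absorbed in the left side. For the other terms, Bernstein's inequality gives $1-q_i(\sigma)\leq(i\theta\sigma)^2/2\leq C\sigma^2$. We obtain
\begin{equation}\label{regular}
1-\varphi(\sigma)\leq C(\sigma^2+\gamma).
\end{equation}
Restriction to a great circle shows that $\varphi$ is positive definite on $\R$. So both $|\varphi(t+\sigma)-\varphi(t)|^2$ and $|\varphi(t+\sigma)-2\varphi(t)+\varphi(t-\sigma)|$ are at most $2(1-\varphi(\sigma))$. Thus a subsequence of the functions $\varphi(|x|)$ converges locally uniformly to a continuous radial function $F$. It is positive definite on $\R^n$, it is non-positive outside $B_1$, and $1-F(x)\leq C|x|^2$. The last inequality shows that its spectral measure has a finite second moment, so $F\in C^2$.

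\emph{Step 2: no mass is lost.} We have $\int_S\varphi(z,\cdot)=Vf_0\to1/\rho$, and the positive part of $\varphi(z,\cdot)$ is supported in a unit ball. Hence $\int_S|\varphi(z,\cdot)|\leq C$. By Fatou's lemma, $F$ is integrable and $\widehat F(0)\geq1/\rho$. On the other hand, for each $R$ some $X_z\cap B_R$ has at least $(\rho-o(1))|B_R|$ points, so (\ref{energy}) gives $\widehat F(0)\leq1/\rho$. Thus $\widehat F(0)=1/\rho$, and consequently
\begin{equation}\label{tails}
\lim_{R\to\infty}\limsup_{\theta\to0}\int_{S\setminus B_R(z)}|\varphi(z,\cdot)|=0 .
\end{equation}

\emph{Step 3: weak stability.} Let $h(z)=\sum_{x\in X}\varphi(z,x)-Nf_0$. The integral operator with kernel $\varphi$ is positive semi-definite and has norm at most $C$. Expanding in spherical harmonics, we get $\int_Sh^2\leq C\sum_{i\geq1}f_iM_i\leq C\gamma V$.

We claim that for all $\varepsilon,R$ there is $K$ such that, for small $\theta$,
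\begin{equation}\label{weak}
\int_{B_K(z)}h^2\leq\frac1K\quad\Longrightarrow\quad X_z\text{ is $\varepsilon$-close on $B_R$ to a member of }\Omega .
\end{equation}
Otherwise take counterexamples with $K\to\infty$ and $\theta\to0$ for which $X_z$ converges to a packing $Y$. Integrate $h\circ\exp_z$ against a fixed test function. The points of $X$ at distance greater than $t$ from $z$ contribute at most $C\int_{S\setminus B_{t-C}(z)}|\varphi(z,\cdot)|$. By (\ref{tails}) we may pass to the limit, and since $Nf_0\to1$ we find that $Y$ is tight for $F$. This contradiction proves (\ref{weak}). As $\int_Sh^2=o(V)$, it follows that $\Omega\neq\emptyset$, so Section \ref{sect:euclid} applies.

\emph{Step 4: near contacts.} Let $b=-F'(1)/2>0$, and let $a'>0$ be small and fixed. For small $\theta$ we have $\varphi(1+s)\leq-bs$ on $[a'/2,a']$. The bound on second differences, together with $\varphi(1)\leq0$, gives
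$$\varphi(1+\sigma)\leq\tfrac12\varphi(1+2\sigma)+C(\sigma^2+\gamma).$$
For $0<\sigma\leq a'$, iterate this until $2^j\sigma\in(a'/2,a']$. The result is $\varphi(1+\sigma)\leq-b\sigma+Ca'\sigma+C\gamma$, with $C$ independent of $a'$. Choose $a'$ with $Ca'\leq b/2$. By (\ref{slack}) and Step 3, the measure
$$\nu=h^2\,dz+\sum_{x,y\in X,\ 1\leq\dist(x,y)\leq1+a'}(\dist(x,y)-1)\,\delta_x$$
has total mass at most $C\gamma V$.

\emph{Step 5: the linear estimate.} We may assume $r\geq R_2+r_0+2$. We take a large integer $j$, put $R=2r+(j+2)R_1+4$, and then take $\varepsilon$ small. Suppose that $X_z$ is $\varepsilon$-close on $B_R$ to $Y\in\Omega$, and define $\tau$ and $\omega$ for this pair. By (\ref{chain}),
$$\alpha_r(z)\leq C_r\sup_{|p|\leq r+1}\omega(p).$$
Conversely, let $|p|\leq r+1+jR_1$ and $z'=\exp_zp$. By (\ref{charts}), $\alpha_r(z')\leq2\varepsilon$, and some $Y'\in\Omega$ is $(\alpha_r(z')+C\theta^2)$-close to $X_z$ on $B_{r-1}(p)$. Proposition \ref{prop:rigid} gives $Y'=gY$, where $g$ moves the points of $B_{r_0}(p)$ by at most $C\varepsilon$. For $x\in Y\cap B_{r_0}(p)$, the point of $Y'$ nearest to $\tau x$ must then be $gx$. Hence $\omega(p)\leq\alpha_r(z')+C\theta^2$.

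All members of $\Omega$ are periodic, so we may apply Lemma \ref{lem:contract} $j$ times, with $\beta\leq\nu(B_{R+1}(z))+C\theta^2$. Choose $j$ with $2^{-j}C_r\leq1/2$, and $K\geq R+1$ as in (\ref{weak}). Then
$$\alpha_r(z)\leq\frac12\sup_{B_R(z)}\alpha_r+C\nu(B_K(z))+C\theta^2 .$$
If no such $Y$ exists, the same inequality holds with $C\geq K$, by (\ref{weak}). Iterating it, we get $\alpha_r(z)\leq C\sum_{i\geq0}2^{-i}\nu(B_{K+iR}(z))+C\theta^2$. It remains to integrate over $z$.
\end{proof}

\section{Stability of polynomial phases}\label{sect:phases}

For $t\in\R/\Z$, let $\|t\|$ be the distance from $t$ to $0$. Write $\Delta_a\psi(x)=\psi(x+a)-\psi(x)$. In the three lemmas below $\eta$ is assumed to be sufficiently small. The first two are variants of known facts from linearity testing and the theory of Gowers norms (compare \cite{BLR,ET}).

\begin{lemma}\label{lem:poly}
Fix $k$ and a Euclidean ball $B$. If a real polynomial $p$ of degree at most $k$ satisfies $\int_B\|p\|\leq\eta$, then for some integer $j$ all coefficients of $p-j$ are $O(\eta)$.
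\end{lemma}

\begin{proof}
By van der Corput's lemma, $\int_Be^{2\pi ip}\to0$ when the largest non-constant coefficient of $p$ tends to infinity. So these coefficients are bounded. By compactness, for small $\eta$ there is an integer $j$ with $|p-j|<1/2$ on $B$. Then $\int_B|p-j|\leq\eta$, and all norms on polynomials of degree at most $k$ are equivalent.
\end{proof}

\begin{lemma}\label{lem:gowers}
Fix $k\geq0$. Let $\psi:\R^n\to\R/\Z$ be measurable, with $\int_{B_4}\|\Delta_{a_0}\cdots\Delta_{a_k}\psi\|\leq\eta$ whenever all $|a_i|\leq8$. Then $\int_{B_4}\|\psi-p\|\leq C\eta$ for some real polynomial $p$ of degree at most $k$.
\end{lemma}

\begin{proof}
Averaging over $a_0$ shows that $\Delta_{a_1}\cdots\Delta_{a_k}\psi$ is within $C\eta$ of a constant in $L^1(B_4)$. This settles the case $k=0$. For $k\geq1$ we may take the constant to be
$$m(a_1,\ldots,a_k)=\frac1{2\pi}\arg\int_{B_4}\exp(2\pi i\Delta_{a_1}\cdots\Delta_{a_k}\psi).$$
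This function is continuous and symmetric. We lift it to a real function with $m(0)=0$.

The identity $\Delta_{b+b'}\psi(x)=\Delta_b\psi(x)+\Delta_{b'}\psi(x+b)$ shows that $m$ is additive in each variable modulo $1$, up to $O(\eta)$. For $|b|\leq4$ this follows by integrating over $B_4\cap(B_4-b)$, and the general case follows by halving $b$. The defect is continuous and vanishes at $0$, so it is $O(\eta)$ as a real number.

A continuous function $g$ on $[0,1]$ which is additive up to $\eta$ and has $g(1)=0$ satisfies $|g|\leq3\eta$. Indeed, if $|g|$ is maximal at $t$, compare with $g(2t)$ or $g(2-2t)$. Apply this along the coordinate axes, in one variable after another. We find that $m$ is within $C\eta$ of the multilinear form $M$ which agrees with it on tuples of the vectors $8e_1,\ldots,8e_n$. This form is symmetric. So $\psi(x)-M(x,\ldots,x)/k!$ satisfies the hypothesis with $k-1$ and $C\eta$, and we finish by induction.
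\end{proof}

The next lemma is a Korn inequality for displacements known only modulo a lattice. The term with $\kappa$ will come from curvature. We write $|x\wedge\xi|^2=|x|^2|\xi|^2-\langle x,\xi\rangle^2$.

\begin{lemma}\label{lem:korn}
Let $\Lambda\subset\R^n$ be a lattice and $\xi_1,\ldots,\xi_n$ a basis of its dual. Let $\Xi$ consist of all $\xi_i$ and all $\xi_i+\xi_j$ with $i<j$. There are $K\geq4$ and $C$ with the following property. Suppose that $\kappa\in\R$, that $v:B_K\to\R^n/\Lambda$ is measurable, and that
$$\int_{B_K\cap(B_K-t\xi)}\big\|\langle\xi,v(x+t\xi)-v(x)\rangle+\kappa t|x\wedge\xi|^2\big\|\,dx\leq\eta\qquad(\xi\in\Xi,\ t\in\R).$$
Then $|\kappa|\leq C\eta$, and $\int_{B_4}\dist(v(x)-Wx-b,\Lambda)\,dx\leq C\eta$ for some skew-symmetric $W$ and some $b$.
\end{lemma}

\begin{proof}
Let $\psi_i=\langle\xi_i,v\rangle$. Write $\approx$ for equality up to a real polynomial of degree at most $2$ and an error $O(\eta)$ in $L^1$. All steps below have bounded length, so for large $K$ all points involved lie in $B_K$.

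By hypothesis $\Delta_{t\xi_i}\psi_i\approx0$ and $\Delta_{t(\xi_i+\xi_j)}(\psi_i+\psi_j)\approx0$. For $i\neq j$ it follows that
$$\Delta_{s\xi_j}\Delta_{t\xi_j}\psi_i\approx\Delta_{s\xi_j}\Delta_{t(\xi_i+\xi_j)}\psi_i\approx-\Delta_{t(\xi_i+\xi_j)}\Delta_{s\xi_j}\psi_j\approx0 .$$
Among $n+1$ basis directions two coincide, so any $n+1$ differences in basis directions take $\psi_i$ to a function $\approx0$. Three more differences remove the polynomial. A difference in an arbitrary direction is a sum of $n$ shifted differences in basis directions. So Lemma \ref{lem:gowers} applies to each $\psi_i$ with $k=n+3$. We obtain a polynomial map $p$ of bounded degree with $\int_{B_4}\dist(v-p,\Lambda)\leq C\eta$.

Apply Lemma \ref{lem:poly} to $\langle\xi,p(x+t\xi)-p(x)\rangle+\kappa t|x\wedge\xi|^2$ as a polynomial in $(x,t)$, and take the part linear in $t$. A quadratic form is determined by its values on $\Xi$. Hence all coefficients of the polynomials
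$$e_{ij}=\tfrac12(\partial_ip_j+\partial_jp_i)+\kappa(|x|^2\delta_{ij}-x_ix_j)$$
are $O(\eta)$. Since $\partial_2^2e_{11}+\partial_1^2e_{22}-2\partial_1\partial_2e_{12}=6\kappa$, we get $\kappa=O(\eta)$. So the symmetric gradient of $p$ is $O(\eta)$. On a finite-dimensional space of polynomial maps, this puts $p$ within $O(\eta)$ of the kernel of the symmetric gradient, which consists of the maps $Wx+b$.
\end{proof}

\section{Finiteness of Delsarte-tight codes}\label{sect:curv}

Let $\Omega$ be as in Section \ref{sect:euclid}, and let $\Lambda(Y)$ be the lattice of all translations preserving $Y\in\Omega$. By Theorem \ref{thm:periodic}(a), there are finitely many such lattices up to isometry. So the constants of Lemma \ref{lem:korn}, including $K$, can be chosen uniformly. For the same reason,
\begin{equation}\label{pointgroup}
\text{a symmetry of $Y\in\Omega$ whose linear part is within $c$ of $I$ is a translation.}
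\end{equation}
For $r\geq1$ define a metric on $\Omega$ by
$$\dd_r(Y,Y')=\min\big(\{1\}\cup\{|b|+r\|G-I\|:\ Y'=GY+b,\ G\in O(n)\}\big).$$
It is $O(n)$-invariant, and $\dd_r(Y-p,Y'-p)\leq(1+|p|/r)\dd_r(Y,Y')$.

A \emph{field} $\mathcal Y$ is a measurable choice of a packing $Y_z\in\Omega$ in each tangent space $T_zS$. Let $E_r(\mathcal Y)$ be the mean of $\dd_r(Y_z,T_{zz'}Y_{z'})$ over all pairs with $\dist(z,z')\leq r$. The next lemma passes from scale $r$ to scale $r^2$ while increasing $E_r/r$ by at most a constant factor.

\begin{lemma}\label{lem:scale}
There are $r_*$ and $C$ such that the following holds if $r\geq r_*$, $R=r^2$ and $\kappa:=R^3\theta^2\leq1$. For every field $\mathcal Y$ there is a field $\mathcal Z$ with
$$\kappa+E_R(\mathcal Z)\leq Cr\,E_r(\mathcal Y).$$
\end{lemma}

\begin{proof}
\emph{Step 1: coordinates.} Note that $R\theta\leq1/r_*$ is small. Fix $o\in S$ and use normal coordinates $x\in B_{2KR}$ about $o$. Identify all tangent spaces with $\R^n$ by parallel transport along radii. The differential of $\exp_o$ at $x$ becomes a symmetric matrix $J_x$, equal to $1$ on $x$ and to $\sin(\theta|x|)/(\theta|x|)$ on $x^\perp$. Thus $J_x=I+O(R^2\theta^2)$, the derivative of $J_x$ is $O(R\theta^2)$, and
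\begin{equation}\label{metric}
\langle\xi,J_x\xi\rangle=|\xi|^2-\frac{\theta^2}6|x\wedge\xi|^2+O(R^4\theta^4)|\xi|^2 .
\end{equation}
For $|x-x'|\leq r$, the map $T_{xx'}$ has linear part $I+O(rR\theta^2)$ and translation part $J_x(x'-x)+O(r^2R\theta^2)$. Therefore
$$m(x,x'):=\dd_r\big(Y_x-J_x(x'-x),Y_{x'}\big)\leq2\dd_r(Y_x,T_{xx'}Y_{x'})+C\kappa/R .$$
Put $\eta=\eta(o)=\kappa/r+r\avg m$, where the mean is over pairs in $B_{2KR}$ with $|x-x'|\leq r$. Then
\begin{equation}\label{meaneta}
\avg_{o\in S}\eta(o)\leq C\big(rE_r(\mathcal Y)+\kappa/r\big).
\end{equation}
In Steps 2--4 we find $Z_o\in\Omega$ such that
\begin{equation}\label{goal}
\kappa\leq C\eta\qquad\text{and}\qquad\avg_{x\in B_{3R}}\dd_r(Y_x,Z_o-x)\leq C\eta .
\end{equation}
This is trivial unless $\eta$ is small, which we now assume.

\emph{Step 2: chains.} Let $l=\lceil8Kr\rceil$. Join $x,x'\in B_{KR}$ by the chain $x_i=x+\frac il(x'-x)+e_i$, $0\leq i\leq l$. Here $e_0=e_l=0$, and the other $e_i$ are independent and uniform in $B_{r/4}$. All steps have length at most $r$. Let $\mu(x,x')$ be the expectation of $\sum_im(x_i,x_{i+1})$.

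Fix $p=x'-x$ and integrate over $x$. Each pair $(x_i,x_{i+1})$ is then distributed with density $O(r^{-n})$. So
\begin{equation}\label{mu}
\int_{B_{KR}\cap(B_{KR}-p)}\mu(x,x+p)\,dx\leq C\eta R^n\qquad\text{for every }p.
\end{equation}
By Fubini's theorem there is $x_*$ such that $\mu_*(x)=\mu(x_*,x)$ has mean $O(\eta)$ on $B_{KR}$. Put $P=Y_{x_*}$ and $\Lambda=\Lambda(P)$.

Suppose that $Y_x=G_0(P-w_0)$ with $G_0\in O(n)$, and that $\mu(x,x')\leq1/2$. Choose a chain with $\sum_im(x_i,x_{i+1})\leq\mu(x,x')$. By the definition of $m$, we can write successively $Y_{x_i}=G_i(P-w_i)$ with
\begin{equation}\label{develop}
\sum_i\Big(r\|G_{i+1}-G_i\|+\big|w_{i+1}-w_i-G_i^{-1}J_{x_i}(x_{i+1}-x_i)\big|\Big)\leq\mu(x,x').
\end{equation}
Call $x$ \emph{regular} if $\mu_*(x)\leq1/2$. Starting the chain at $x_*$, we see that a regular $x$ satisfies
$$Y_x=G_x(P-x-v(x)),\qquad\|G_x-I\|\leq\mu_*(x)/r .$$
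By (\ref{pointgroup}), the matrix $G_x$ and the class $v(x)\in\R^n/\Lambda$ are unique, even under the weaker condition $\|G_x-I\|\leq1/r$. The points which are not regular have measure $O(\eta R^n)$, and we set $v=0$ there.

\emph{Step 3: increments along dual vectors.} Let $\xi\in\Xi$. Suppose that $x$ and $x'=x+t\xi$ are regular and $\mu(x,x')\leq1/2$. Put $\bar\mu=\mu_*(x)+\mu(x,x')$. Use (\ref{develop}) with $G_0=G_x$ and $w_0=x+v(x)$. Then $\|G_i-I\|\leq\bar\mu/r\leq1/r$ for all $i$, so by uniqueness $w_l\equiv x'+v(x')\pmod\Lambda$.

The total variation of $G_i^{-1}J_{x_i}$ along the chain is $O(\bar\mu/r+R^2\theta^2)$. Summation by parts therefore removes the vectors $e_i$ from (\ref{develop}):
$$w_l-w_0=\frac tl\sum_{i<l}G_i^{-1}J_{x_i}\xi+O(\bar\mu+\kappa/r).$$
Take the inner product with $\xi$. The rotations now matter only to second order, because $\langle G_i\xi,\xi\rangle=|\xi|^2-\frac12|G_i\xi-\xi|^2$. Also $|x_i\wedge\xi|^2=|x\wedge\xi|^2+O(rR)$. By (\ref{metric}),
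$$\langle G_i\xi,J_{x_i}\xi\rangle=|\xi|^2-\frac{\theta^2}6|x\wedge\xi|^2+O\Big(\frac{\bar\mu^2}{r^2}+\frac{R^2\theta^2}r+rR\theta^2+R^4\theta^4\Big).$$
Since $|t|\leq CR=Cr^2$ and $\kappa\leq1$, we conclude that
$$\Big\|\langle\xi,v(x+t\xi)-v(x)\rangle+\frac{\theta^2}6t|x\wedge\xi|^2\Big\|\leq C(\bar\mu+\kappa/r).$$
For the excluded pairs $x,x'\in B_{KR}$ this inequality is trivial, as $\bar\mu>1/2$. By (\ref{mu}), Lemma \ref{lem:korn} applies to $x\mapsto v(Rx)$ with parameters $\kappa/6$ and $C\eta$. It gives $\kappa\leq C\eta$, and a skew-symmetric $W$ and a vector $b$ with
\begin{equation}\label{affine}
\avg_{x\in B_{4R}}\dist(v(x)-Wx-b,\Lambda)\leq C\eta .
\end{equation}

\emph{Step 4: the new packing.} Let $|x-x'|\leq r$. The argument of Step 2 for the chain consisting of a single step gives
$$\dist(v(x')-v(x),\Lambda)\leq C\big(m(x,x')+\mu_*(x)+\kappa/r\big).$$
Averaging and using (\ref{affine}), we see that $\dist(Wp,\Lambda)$ has mean $O(\eta)$ over $p\in B_r$. By Lemma \ref{lem:poly}, $r\|W\|\leq C\eta$. Hence $e^Wx=x+Wx+O(\eta^2)$ on $B_{3R}$. Put $Z_o=e^{-W}(P-b)$, so that $Z_o-x=e^{-W}(P-e^Wx-b)$. For regular $x\in B_{3R}$,
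$$\dd_r(Y_x,Z_o-x)\leq\mu_*(x)+\dist(v(x)-Wx-b,\Lambda)+C\eta .$$
This proves (\ref{goal}). After doubling $C$ we can choose $Z_o$ from a countable dense subset of $\Omega$, and hence measurably in $o$. This defines $\mathcal Z$.

\emph{Step 5: comparing neighbors.} Let $\dist(o,o')\leq R$ and $Z'=T_{oo'}Z_{o'}$. On $B_R(o)$, the change of normal coordinates differs from $T_{oo'}$ by $O(\kappa)$, according to (\ref{charts}). The two identifications of a tangent space differ from the linear part of $T_{oo'}$ by the holonomy of a geodesic triangle, which is $I+O(R^2\theta^2)$. So (\ref{goal}) at $o$ and at $o'$ yields
$$\avg_{x\in B_R}\dd_r(Z_o-x,Z'-x)\leq\eta':=C(\eta(o)+\eta(o')).$$
If $\eta'$ is small, then $Z'=GZ_o+b'$ with $r\|G-I\|<1$. By (\ref{pointgroup}),
$$\dd_r(Z_o-x,Z'-x)\geq\min\{1,\dist(Gx+b'-x,\Lambda(Z'))\}.$$
Lemma \ref{lem:poly} now gives $R\|G-I\|+\dist(b',\Lambda(Z'))\leq C\eta'$. Hence $\dd_R(Z_o,Z')\leq C\eta'$, and this is trivially true if $\eta'$ is not small.

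Averaging and using (\ref{meaneta}), we get $\kappa+E_R(\mathcal Z)\leq C(rE_r(\mathcal Y)+\kappa/r)$. For large $r_*$ the last term is absorbed in the left side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Suppose the theorem fails. Then for every $k\geq3$ there are $\theta<1/k$, a code, and an admissible function with
\begin{equation}\label{contra}
\gamma<\theta^{2/3}\log^{-k}(1/\theta).
\end{equation}
Pass to the subsequence and the set $\Omega$ given by Proposition \ref{prop:local}. For small $\theta$ write $\theta^{-2/3}=r^{2^j}$ with $r\in[r_*,r_*^2)$ and $1\leq j\leq C\log\log(1/\theta)$.

Let $r'=R_2+r_*^2+3$. Choose a field $\mathcal Y$ such that $Y_z$ is $(\alpha_{r'}(z)+\theta^2)$-close to $X_z$ on $B_{r'}$ whenever $\alpha_{r'}(z)<1$. By (\ref{charts}) and Proposition \ref{prop:rigid},
$$\dd_r(Y_z,T_{zz'}Y_{z'})\leq C(\alpha_{r'}(z)+\alpha_{r'}(z')+\theta^2)\qquad\text{for }\dist(z,z')\leq r .$$
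Proposition \ref{prop:local} then gives $E_r(\mathcal Y)\leq C(\gamma+\theta^2)$.

Apply Lemma \ref{lem:scale} $j$ times. Each application multiplies the ratio of $E$ to the scale by at most $C$. In the last one $R=\theta^{-2/3}$ and $\kappa=1$. So
$$1\leq C^{j+1}\theta^{-2/3}(\gamma+\theta^2)\leq\theta^{-2/3}(\gamma+\theta^2)\log^{C}(1/\theta),$$
with constants independent of $k$. This contradicts (\ref{contra}) for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
A Delsarte-tight $(d,N,\cos\theta)$-code has $N=A(d,\theta)=L(d,\theta)$. By Theorem \ref{thm:gap}, $\theta\geq\theta_0$, so $N$ is bounded.

Fix $N\geq2$ and one Delsarte-tight $(d,N,s)$-code, with polynomial $f$. By (\ref{slack}) with $\gamma=0$, the inner products of distinct points in any $(d,N,s)$-code are roots of $f$. So there are finitely many $(d,N,s)$-codes up to isometry. None of them has all these inner products below $s$, since its small perturbations would give infinitely many. Hence $s$ is the least value for which a $(d,N,s)$-code exists. Thus $s$ is determined by $N$, and the theorem follows.
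\end{proof}

\section{Dimensions where the Euclidean bound is sharp}\label{sect:sharp}

Part (a) of the next lemma is the usual construction from flat pieces. Part (b) adapts the averaging argument of Cohn and Zhao \cite{CZ}, which goes from the sphere to Euclidean space.

\begin{lemma}\label{lem:transfer}
As $\theta\to0$, the following hold.
\begin{enumerate}[(a)]
\item $A(d,\theta)\geq(1-C\theta^{2/3})\rho_nV$.
\item $L(d,\theta)\leq(1+o(1))V/\widehat F(0)$ for every auxiliary function $F$ with $\widehat F(0)>0$. If $\int|x|^2|F|<\infty$, the error $o(1)$ is $O(\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $R=\theta^{-2/3}$, and take the Voronoi cells of a maximal $R$-separated subset of $S$. They are convex, and each lies between concentric balls of radii $R/2$ and $R$. Removing the $1$-neighborhoods of their boundaries loses a proportion $O(1/R)$ of the volume. On each cell, normal coordinates distort lengths and volumes by a factor $1+O(R^2\theta^2)$. Fill what remains of each cell with a translate of an optimal packing dilated by this factor, chosen to contain at least the average number of points. Both losses are $O(\theta^{2/3})$.

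(b) Let $w(p)=w_0(\sqrt\theta\,p)$, where $w_0\geq0$ is a non-zero smooth radial function supported in $B_1$. Define
$$\varphi(x,y)=\int_Sw(\exp_z^{-1}x)\,w(\exp_z^{-1}y)\,F(\exp_z^{-1}x-\exp_z^{-1}y)\,dz .$$
This kernel is continuous, invariant under isometries, and positive definite. It is non-positive for $\dist(x,y)\geq1$, because $\exp_z^{-1}$ does not decrease distances. The Jacobian of $\exp_z$ is $1+O(\theta)$ on the support of $w$. So the corresponding function $f$ satisfies $f(1)=(1+O(\theta))\int w^2$ and
$$Vf_0=\iint w(p)w(q)F(p-q)\,dp\,dq+O(\theta)\int w^2 .$$
Finally, $\int w(p)w(p+x)\,dp=(1+O(\min\{1,\theta|x|^2\}))\int w^2$, which gives both claims.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
For $n=8$ and $n=24$ there are Schwartz auxiliary functions with $\widehat F(0)=1/\rho_n$ \cite{Via,CKMRV}. Apply both parts of Lemma \ref{lem:transfer}.
\end{proof}

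The same proof covers $d=3$ if one uses the planar function from the recent preprint \cite{OAI}.

\begin{proof}[Proof of Theorem \ref{thm:periodic}(b)]
By Lemma \ref{lem:transfer}, both $A(d,\theta)/V$ and $L(d,\theta)/V$ tend to $\rho_n$. Proposition \ref{prop:local} then gives a $C^2$ auxiliary function with a tight packing. This packing has density $\rho_n$ by Lemma \ref{lem:basic}(b), and it is periodic by Theorem \ref{thm:periodic}(a).
\end{proof}

\end{document}
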